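# Hofer geodesics: absolute minimality up to half the shortest period, and a time-dependent counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** McDuff and Slimowitz proved that an autonomous Hamiltonian flow without fast closed orbits minimizes Hofer length *in its homotopy class*. We prove that, on every closed symplectic manifold, such a flow minimizes length among *all* paths with the same endpoints for half of the time. The constant 1/2 is optimal. This gives the Hofer norm of every element of a semifree Hamiltonian circle action, and a lower bound for the Hofer norm of an arbitrary autonomous flow. We also show that the time-dependent version of their theorem, which they expected to hold, is false in every dimension at least four.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold. A Hamiltonian $F:[0,1]\times M\to\mathbb R$ generates a path $\phi_F^t$ in $\mathrm{Ham}(M)$ of length
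$$\ell(F)=\int_0^1\operatorname{osc}F_t\,dt,\qquad \operatorname{osc}=\max-\min .$$
The Hofer norm is $\|\phi\|=\inf\{\ell(F):\phi_F^1=\phi\}$. The path is *absolutely minimizing* if $\ell(F)=\|\phi^1_F\|$. It is *minimizing in its homotopy class* if no path homotopic to it with fixed endpoints is shorter.

A closed orbit of period $T$ is a solution $\mathbb R/T\mathbb Z\to M$ of Hamilton's equation; $T$ need not be the minimal period. For an autonomous Hamiltonian $H$, consider the condition

> **(P)** $H$ has no nonconstant contractible closed orbit of period less than $1$.

### Previous results

*Minimality in the homotopy class.* Following Hofer [Ho] and Lalonde–McDuff [LM], McDuff and Slimowitz [MS, Theorem 1.4] proved that $\{\phi_H^t\}_{t\in[0,1]}$ is minimizing in its homotopy class if (P) holds both for $H$ and for the linearized flows at its critical points. Related results are due to Entov [En] and Oh [Oh1, Oh2]. Schlenk [Schl] and Usher [U1] removed the hypothesis on the linearized flows, so (P) alone suffices.

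*Absolute minimality.* The difficulty here is that $\pi_1\mathrm{Ham}(M)$ is rarely known. The principal known cases are:

- half rotations of $S^2$ [LM], and certain rotations of $\mathbb CP^2$ and its one-point blow-up [Sl];
- weakly exact or symplectically aspherical $M$ (McDuff [Mc1], Kerman–Lalonde [KL]);
- on arbitrary $M$, geodesics satisfying smallness conditions that depend on $M$ (McDuff [Mc1]);
- flows of certain functions of $H$, when $H$ has no nonconstant contractible closed orbit of any period (Usher [U3]).

*Time-dependent Hamiltonians.* Suppose $H_t$ has a fixed maximum point, a fixed minimum point, and no nonconstant closed trajectories. Under isolation or nondegeneracy assumptions, minimality was proved on $\mathbb R^{2n}$ by Siburg [Si], and on weakly exact or aspherical manifolds in [Oh1, KL]. McDuff and Slimowitz wrote that it "seems very likely" that their theorem holds on general $M$ in the time-dependent case [MS, §1.1].

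### New results

Let $r(M)\in(0,\infty]$ be the infimum of $\omega(A)$ over classes $A\ne0$ for which some genus zero Gromov–Witten invariant $\langle[pt],a,b\rangle_A$ is nonzero. Thus $r(M)=\infty$ exactly when $M$ is not strongly uniruled.

**Theorem A.** *Let $(M,\omega)$ be any closed connected symplectic manifold, and let $H:M\to\mathbb R$ satisfy* (P). *Then*
$$\|\phi_H^t\|=t\operatorname{osc}H\qquad\text{for all }0\le t\le \tfrac12 .$$
*The same equality holds for every $t\in[\frac12,1]$ with $2t\operatorname{osc}H\le r(M)$.*

The main point is the first assertion. It assumes nothing about $M$, about $\pi_1\mathrm{Ham}(M)$, about the size of $H$, or about its critical points. The second assertion is in the spirit of [Mc1, Mc2]. It shows that the restriction to a homotopy class can be deleted from the McDuff–Slimowitz theorem whenever $M$ is not strongly uniruled.

**Corollary 1.** *If $H$ generates a semifree action of $\mathbb R/\mathbb Z$, then*
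$$\|\phi_H^t\|=\min(t,1-t)\operatorname{osc}H\qquad(0\le t\le1).$$
*In particular, the constant $1/2$ in Theorem A is optimal.*

**Corollary 2.** *Let $H$ be any autonomous Hamiltonian. Let $\tau(y)\in[0,\infty]$ be the infimum of the periods of the nonconstant contractible closed orbits in $H^{-1}(y)$. Then for all $t\ge0$,*
$$\|\phi_H^t\|\ \ge\ \int_{\min H}^{\max H}\min\{t,\ \tau(y)-t\}\,dy .$$

**Corollary 3.** *Suppose $H$ is nonconstant and all its contractible closed orbits are constant. Then $f\mapsto\phi^1_{f\circ H}$ is an isometric group embedding of $\big(C^\infty([\min H,\max H])/\mathbb R,\ \operatorname{osc}\big)$ into $\mathrm{Ham}(M)$.*

Under the hypothesis of Corollary 3, Usher [U3, Theorem 1.1] embedded an infinite-dimensional normed space with distortion at most $2$. He noted that his embedding is isometric if, in addition, the asymptotic spectral invariants descend to $\mathrm{Ham}(M)$.

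Our second theorem answers the time-dependent question of [MS] in the negative.

**Theorem B.** *Let $(B,\omega_B)$ be a closed connected symplectic manifold of positive dimension, and give $S^2$ area $1$. For every sufficiently large $\mathsf A$, the manifold $M=(S^2\times B,\ \omega_{S^2}\oplus \mathsf A\,\omega_B)$ carries a smooth Hamiltonian $H_t$, $t\in[0,1]$, and a finite set $\mathcal P$ such that:*

1. *Each $H_t$ is a Morse function with critical set $\mathcal P$. Its global maximum point and global minimum point are unique and independent of $t$.*
2. *For all $0\le s<t\le1$, the fixed point set of $\phi_H^t\circ(\phi_H^s)^{-1}$ is $\mathcal P$, and all these fixed points are nondegenerate.*
3. *The path $\{\phi_H^t\}_{t\in[0,1]}$ is not minimizing in its homotopy class.*

By (2), neither the flow nor its linearizations at $\mathcal P$ have a nonconstant closed trajectory on any time interval. For $B=T^2$, the example also contradicts Theorem A of the preprint [Oh4] as stated there.

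Theorem A uses the results from Floer theory listed in §2. The proof of Theorem B, in §5, is elementary and independent of the rest of the paper.

## 2. Results used from Floer theory

Let $\Lambda$ be the Novikov field of series $\lambda=\sum_g\lambda_gq^g$, where $g\in\omega(\pi_2M)$, $\lambda_g\in\mathbb C$, and only finitely many nonzero terms have $g$ below any given bound. Put
$$V=H_*(M;\mathbb C),\qquad QH=V\otimes\Lambda,$$
and let $*$ be the quantum product, with unit $[M]$. For a series $a=\sum a_gq^g$ in $\Lambda$ or $QH$, put $\nu(a)=\max\{-g:a_g\neq0\}$, with $\nu(0)=-\infty$.

We use the sign conventions of [U2]; the statements in §1 do not depend on this choice. For nondegenerate $F$, the spectral invariant $c(a,F)$ is the infimum of the action levels of Floer cycles representing $a$ under the canonical (PSS) isomorphism $QH\cong HF(F)$. It extends by continuity to all $F$. It is finite for $a\ne0$, and we set $c(0,F)=-\infty$.

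The first four properties below are standard [Schw, Oh3, U2].

**(F1) Normalization.** $c(a,0)=\nu(a)$.

**(F2) Continuity.** For $a\ne0$,
$$\int_0^1\min(F_t-F'_t)\,dt\le c(a,F)-c(a,F')\le\int_0^1\max(F_t-F_t')\,dt .$$

**(F3) Triangle inequality.** $c(a*b,F\#F')\le c(a,F)+c(b,F')$, where $(F\#F')_t=F_t+F'_t\circ(\phi_F^t)^{-1}$. Note that $sH\#s'H=(s+s')H$ for autonomous $H$.

**(F4) Small functions.** If $f$ is a Morse function and $s>0$ is sufficiently small, then $c([pt],sf)=s\min f$.

The next property describes the action of the Seidel representation [Se]; see [MSa, §12.5] and [Mc2, §2].

**(F5) Change of path.** If $\phi_F^1=\phi_{F'}^1$, there are an invertible even element $S\in QH$ and a constant $C\in\mathbb R$ such that $c(a,F')=c(S*a,F)+C$ for all $a$.

Following [U1], call an autonomous $F$ *slow* if all its contractible closed orbits of period at most $1$ are constant. Call it *flat* if the linearized flows at its critical points have no nonconstant closed orbit of period at most $1$.

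**(F6) Approximation** [U1, Theorem 4.5]. Every slow function is a uniform limit of slow flat Morse functions.

Let $F$ be a slow flat Morse function. Its contractible $1$-periodic orbits are its critical points, and they are nondegenerate. Using constant cappings, write $CF(F)=C(F)\otimes\Lambda$, where $C(F)$ is the complex vector space spanned by the critical points. The generator $xq^g$ has action $F(x)-g$.

**(F7) Circle symmetry.** For a slow flat Morse function $F$, the auxiliary data can be chosen so that classes of nonzero symplectic area contribute neither to the Floer differential nor to the canonical isomorphism. That is, $\partial=\partial_0\otimes1$ for a differential $\partial_0$ on $C(F)$, and the isomorphism $QH\to HF(F)$ is $\Phi_0\otimes1$ for an isomorphism $\Phi_0:V\to H(C(F),\partial_0)$.

This is the $S^1$-equivariant vanishing argument of Fukaya–Ono [FO] and Liu–Tian [LT], which also underlies [MS]. For slow Hamiltonians see [Oh2, §5], and [U2, §4], where it is applied to both the differential and the PSS map.

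We recall the reason for (F7). The canonical isomorphism can be computed by continuation from a small Morse function. With data independent of the circle variable, rotation acts on the compactified spaces of Floer cylinders and continuation cylinders. A fixed point is a broken cylinder that is independent of the circle variable and has no bubbles, so it has zero area. In a class of nonzero area the action therefore has finite stabilizers. A moduli space of virtual dimension $0$ then has a quotient of virtual dimension $-1$, and its count vanishes.

## 3. Proof of Theorem A

### 3.1. A lower bound that does not depend on the path

Define
$$\Delta(F)=\inf_{a\in QH\setminus\{0\}}\big(c(a,F)-c([pt]*a,F)\big),$$
where the difference is $+\infty$ if $[pt]*a=0$. Differences of this kind appear in Floer-theoretic Lusternik–Schnirelmann theory [Schw]. The idea of eliminating $\pi_1\mathrm{Ham}$ by using differences of action levels appears, for the boundary depth, in [U3].

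**Lemma 3.1.** *For all Hamiltonians $F,F'$:*

1. $0\le\Delta(F)\le\ell(F)$;
2. $|\Delta(F)-\Delta(F')|\le\ell(F-F')$;
3. *if $\phi_F^1=\phi_{F'}^1$, then $\Delta(F)=\Delta(F')$.*

*Consequently $\Delta(F)\le\|\phi_F^1\|$.*

*Proof.* By (F3) and (F1), $c([pt]*a,F)\le c([pt],0)+c(a,F)=c(a,F)$. Hence $\Delta(F)\ge0$. Taking $a=[M]$ and using (F1) and (F2), we get
$$\Delta(F)\le c([M],F)-c([pt],F)\le\int_0^1\max F_t\,dt-\int_0^1\min F_t\,dt=\ell(F).$$
Statement (2) follows by applying (F2) to $a$ and to $[pt]*a$.

For (3), take $S$ as in (F5). Then
$$c(a,F')-c([pt]*a,F')=c(S*a,F)-c([pt]*(S*a),F).$$
Since $a\mapsto S*a$ is a bijection of $QH\setminus\{0\}$, the two infima agree. The last assertion follows from (1) and (3). ∎

### 3.2. One basis for all times

**Lemma 3.2.** *Let $H$ be a slow flat Morse function with $\min H=0$ and $\max H=L$. There are a basis $e_1,\dots,e_k$ of $V$ and numbers $h_1,\dots,h_k\in[0,L]$ such that*
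$$c\Big(\sum_i\lambda_ie_i,\ sH\Big)=\max_i\big(\nu(\lambda_i)+sh_i\big)\tag{3.1}$$
*for all $\lambda_i\in\Lambda$ and all $s\in[0,1]$. Moreover,*
$$c([pt],H)=0,\qquad c([pt],-H)=-L.\tag{3.2}$$

*Proof.* For $0<s\le1$, the function $sH$ is slow, flat and Morse, so (F7) applies. A chain $\sum x_gq^g$ with $x_g\in C(sH)$ is a cycle representing $\sum a_gq^g$ if and only if each $x_g$ is a $\partial_0$-cycle representing $\Phi_0(a_g)$. Its action level is the maximum over $g$ of (the level of $x_g$) $-\,g$. We can therefore minimize separately for each $g$. This gives
$$c\Big(\sum_ga_gq^g,\ sH\Big)=\max_g\big(c(a_g,sH)-g\big).\tag{3.3}$$
It also shows that $c(a,sH)/s$ is a critical value of $H$ for each $a\in V\setminus\{0\}$.

By (F2), the function $s\mapsto c(a,sH)/s$ is continuous on $(0,1]$. It takes finitely many values, so it equals a constant $\mu(a)\in[0,L]$. By (F4), $\mu([pt])=\min H=0$. The same argument applied to $-H$ gives $c([pt],-H)=\min(-H)=-L$. This proves (3.2).

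The sets $\{0\}\cup\{a:\mu(a)\le y\}$, for $y\in\mathbb R$, form an increasing family of linear subspaces of $V$. Choose a basis $e_i$ adapted to this flag and put $h_i=\mu(e_i)$. Then
$$\mu\Big(\sum z_ie_i\Big)=\max\{h_i:z_i\ne0\}\qquad(z_i\in\mathbb C\text{, not all zero}).$$
Substituting this in (3.3) gives (3.1) for $s>0$. For $s=0$, (3.1) is (F1). ∎

### 3.3. Interpolation

The next step is a non-Archimedean analogue of Riesz–Thorin interpolation. We bound the operator $[pt]*$ from the filtration at time $0$ to the filtration at time $1$, and from time $1$ to time $0$. Averaging gives a bound from time $1/2$ to itself.

**Proposition 3.3.** *Let $H$ be a slow flat Morse function, and let $L=\operatorname{osc}H$. Then*
$$\Delta(tH)\ge tL\quad(0\le t\le\tfrac12),\qquad\quad \Delta(tH)\ge\min\{tL,\ r(M)-tL\}\quad(0\le t\le1).$$

*Proof.* By Lemma 3.1(2), we may add a constant to $H$ and assume $\min H=0$. Take $e_i,h_i$ from Lemma 3.2 and write
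$$[pt]*e_i=\sum_jP_{ij}e_j,\qquad P_{ij}\in\Lambda.$$
Let $I$ be the set of pairs $(i,j)$ with $P_{ij}\neq0$. It is nonempty because $[pt]*[M]\ne0$. For $(i,j)\in I$, put
$$E_{ij}=-\nu(P_{ij}),\qquad d_{ij}=(L-h_i)+h_j\in[0,2L].$$

The triangle inequality, together with (3.1) and (3.2), gives
$$c([pt]*e_i,\,H)\le c([pt],H)+c(e_i,0)=0,$$
$$c([pt]*e_i,\,0)\le c([pt],-H)+c(e_i,H)=h_i-L .$$
Evaluating the left sides by (3.1), we obtain $E_{ij}\ge h_j$ and $E_{ij}\ge L-h_i$. Hence
$$E_{ij}\ge\tfrac12d_{ij}\qquad\text{for all }(i,j)\in I.\tag{3.4}$$

Now let $a=\sum\lambda_ie_i\ne0$ and $t\in[0,1]$. By (3.1) and the ultrametric inequality for $\nu$,
$$c([pt]*a,tH)\le\max_{(i,j)\in I}\big(\nu(\lambda_i)-E_{ij}+th_j\big)\le c(a,tH)-\min_{(i,j)\in I}\big(E_{ij}+t(h_i-h_j)\big).$$
Since $h_i-h_j=L-d_{ij}$, it follows that
$$\Delta(tH)\ge tL+\min_{(i,j)\in I}\,(E_{ij}-t\,d_{ij}).\tag{3.5}$$
For $t\le1/2$, the minimum is nonnegative by (3.4). This is the first assertion.

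For the second, fix $(i,j)\in I$. If $E_{ij}=0$, then $d_{ij}=0$ by (3.4), so $E_{ij}-td_{ij}=0$. If $E_{ij}>0$, the coefficient of $q^{E_{ij}}$ in $[pt]*e_i$ is nonzero. Then $\langle[pt],e_i,b\rangle_A\neq0$ for some $b$ and some $A$ of area $E_{ij}$. Thus $E_{ij}\ge r(M)$, and $E_{ij}-td_{ij}\ge r(M)-2tL$. Now apply (3.5). ∎

*Proof of Theorem A.* If $H$ satisfies (P), then $\theta H$ is slow for every $\theta\in(0,1)$. By (F6), $H$ is therefore a uniform limit of slow flat Morse functions. By Lemma 3.1(2), both inequalities of Proposition 3.3 pass to the limit and hold for $H$. For the values of $t$ in the theorem, they give
$$t\operatorname{osc}H\le\Delta(tH)\le\|\phi_H^t\|\le t\operatorname{osc}H.\qquad∎$$

## 4. Proofs of the corollaries

*Corollary 1.* Every nonconstant orbit of a semifree action has minimal period $1$, so (P) holds. Theorem A gives the formula for $t\le1/2$. For $t\ge1/2$, use $\phi_H^t=(\phi_H^{1-t})^{-1}$. ∎

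*Corollary 2.* We may assume $H$ is nonconstant. Let $U\subset[\min H,\max H]$ be the set of regular values. It is open, and it has full measure by Sard's theorem.

The function $\tau$ is lower semicontinuous on $U$. Indeed, consider contractible closed orbits of bounded period on levels $y_n\to y\in U$. Their periods are bounded away from zero, because $X_H$ does not vanish on the compact set $H^{-1}(y)$. A subsequence therefore converges to a nonconstant contractible closed orbit on $H^{-1}(y)$, and the periods converge to its period.

Let $u$ be smooth and compactly supported in $U$, with $0\le u\le\min(t,\tau/2)$. Let $f$ be a primitive of $u$, and put $F=f\circ H$. Since $X_F=u(H)X_H$, the function $2F$ satisfies (P). Theorem A gives $\|\phi_F^1\|=\operatorname{osc}F=\int u$, where all integrals are over $[\min H,\max H]$.

The function $tH-F$ Poisson commutes with $F$ and is a nondecreasing function of $H$. Its oscillation is $\int(t-u)$. Therefore
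$$\|\phi_H^t\|\ge\|\phi_F^1\|-\|\phi^1_{tH-F}\|\ge\int(2u-t).$$
By lower semicontinuity, the supremum of $\int u$ over the allowed $u$ is $\int\min(t,\tau/2)$. The result follows because $2\min(t,\tau/2)-t=\min(t,\tau-t)$. ∎

*Corollary 3.* Functions of $H$ Poisson commute, so the map is a homomorphism. Every function $2f\circ H$ satisfies (P), so $\|\phi^1_{f\circ H}\|=\operatorname{osc}f$ by Theorem A. ∎

## 5. Proof of Theorem B

Let $h:S^2\to[0,1]$ be the height function, with $h(S)=0$ at the south pole and $h(N)=1$ at the north pole. Its flow $R^\alpha$ is the rotation of period $1$. Away from the poles we use coordinates $(c,\theta)$, where $c=h$ and $\theta\in\mathbb R/2\pi\mathbb Z$. We also regard $h$ and $R^\alpha$ as defined on $M=S^2\times B$. The antipode of $z\in S^2$ is written $-z$.

Our path is essentially an almost full rotation, followed by a short flow of a function $K$. We will shorten it by conjugating the full rotation.

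### 5.1. The function $K$

**Lemma 5.1.** *There is a smooth function $K$ on $S^2\times B$ with the following properties.*

**(K1)** *There are $\eta\in(0,\frac14)$ and Morse functions $g_\pm$ on $B$ such that $K=h/2+g_-$ on $\{h<\eta\}$ and $K=h/2+g_+$ on $\{h>1-\eta\}$.*

**(K2)** *If $dK=\kappa\,dh$ at a point where $0<h<1$, then $0<\kappa<1$.*

**(K3)** *$K$ has a unique global maximum point, which lies in $\{h=1\}$, and a unique global minimum point, which lies in $\{h=0\}$.*

**(K4)** *Put $G=K-h$. There is a smooth null-homotopic map $\sigma:B\to S^2$ with*
$$\max_{y\in B}G(\sigma(y),y)-\min_{y\in B}G(-\sigma(y),y)<\operatorname{osc}K-1 .$$

*Proof.* **Step 1: construction.** Choose a Morse function $m$ on $B$ with unique global maximum and minimum points. After adding a constant and multiplying by a large constant, the Morse lemma lets us assume the following:

- the set $\{m\ge-4\}$ is a coordinate ball $\{|y|\le2\}$, on which $m(y)=-|y|^2$;
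- the minimum $m_0=\min m$ satisfies $m_0\le-6$.

In this ball write $y=(w,v)\in\mathbb C\times\mathbb R^{\dim B-2}$.

Choose a smooth nondecreasing function $\rho:[0,1]\to[0,1/\sqrt3]$ that equals $0$ near $0$, equals $1/\sqrt3$ near $1$, and satisfies $(\rho^2)'\le2/5$. This is possible because $1/3<2/5$. Put
$$D=\tfrac23-2\rho^2\ \ge 0,$$
and fix $\delta\in(0,\frac14)$ with $2\delta\max\rho'<1/10$.

Let $\chi:\mathbb C\to[0,1]$ be smooth, equal to $1$ on $\{|w|\le1/2\}$, and supported in $\{|w|<1\}$. Let $\xi(v)\in[0,1]$ be smooth, equal to $1$ on $\{|v|\le1\}$, and supported in $\{|v|<3/2\}$. If $\dim B=2$, set $\xi=1$. Define
$$k(c,\theta,y)=m(y)-D(c)\,\xi(v)\,\chi\!\left(\frac{w-\rho(c)e^{i\theta}}{\delta}\right),\qquad K_0=k+\frac h2 .$$
The subtracted term is supported in $\{|y|<2\}$ and is extended by zero. Near the south pole $\rho=0$, and near the north pole $D=0$. In both regions $k$ depends only on $y$, so $k$ is smooth on $M$.

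Since $k\le m$, the unique maximum point of $K_0$ is $(N,0)$, with value $1/2$. Over the coordinate ball $K_0\ge-4-\frac23$, and elsewhere $K_0=m+h/2$. So $K_0$ has a unique minimum point, which lies in $\{h=0\}$ and has value $m_0$. Thus $K_0$ satisfies (K3), and
$$\operatorname{osc}K_0-1=-\tfrac12-m_0.\tag{5.1}$$

**Step 2: (K2) for $K_0$.** If $dK_0=\kappa\,dh$, then $d_yk=0$ and $\kappa=\frac12+\partial_ck$. We must show that $|\partial_ck|<1/2$.

Outside the coordinate ball, or where $|w-\rho e^{i\theta}|>\delta$, we have $\partial_ck=0$. At the remaining points, the equation $\nabla_wk=0$ reads $D\xi\,\delta^{-1}\nabla\chi=-2w$. Here $\chi$ and $\nabla\chi$ are evaluated at $(w-\rho e^{i\theta})/\delta$. Hence
$$\begin{aligned}
\partial_ck&=-D'\xi\chi+\rho'\,\big\langle D\xi\,\delta^{-1}\nabla\chi,\ e^{i\theta}\big\rangle\\
&=2(\rho^2)'\xi\chi-2\rho'\langle w,e^{i\theta}\rangle\\
&=(\rho^2)'\,(2\xi\chi-1)-2\rho'\,\langle w-\rho e^{i\theta},e^{i\theta}\rangle .
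\end{aligned}$$
It follows that $|\partial_ck|\le\frac25+2\delta\max\rho'<\frac12$.

**Step 3: the map $\sigma$.** Put $G_0=K_0-h=k-h/2$. The function $\bar\rho(c)=\rho(c)+\delta c/2$ is a homeomorphism from $[0,1]$ onto $[0,\bar\rho(1)]$, and $\bar\rho(1)<1$. On the ball $Q=\{|y|\le1\}$ define a continuous map to $S^2$ by
$$\sigma(w,v)=\begin{cases}S,&w=0,\\ (c,\theta),&w=\bar\rho(c)e^{i\theta},\ 0<c<1,\\ N,&|w|\ge\bar\rho(1).\end{cases}$$

If $y\in Q$ and $|w|=\bar\rho(c)$ with $0\le c<1$, then both cutoff functions equal $1$ at $(\sigma(y),y)$. Using $\rho(c)^2\le2c/5$, we get
$$G_0(\sigma(y),y)\le-\rho(c)^2-D(c)-\frac c2=-\frac23+\rho(c)^2-\frac c2\le-\frac23 .$$
If $y\in Q$ and $|w|\ge\bar\rho(1)$, then $G_0(\sigma(y),y)=m(y)-\frac12\le-\frac56$.

Since $Q$ is contractible, there is a homotopy $\sigma_s:Q\to S^2$ from $\sigma_0=\sigma$ to $\sigma_1\equiv N$. Extend each $\sigma_s$ to $B$ by setting it equal to $\sigma_{\max(s,|y|-1)}(y/|y|)$ on $\{1\le|y|\le2\}$, and to $N$ outside the coordinate ball. This extends $\sigma$ to a continuous null-homotopic map on $B$. For $y\notin Q$ we have $G_0(\cdot,y)\le m(y)\le-1$. Therefore
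$$\max_yG_0(\sigma(y),y)\le-\tfrac23 .$$

Outside the coordinate ball, $-\sigma(y)=S$ and $G_0(S,y)=m(y)\ge m_0$. Over the ball, $G_0\ge-4-\frac23-\frac12>m_0$. Consequently
$$\max_yG_0(\sigma(y),y)-\min_yG_0(-\sigma(y),y)\le-\tfrac23-m_0 .$$
By (5.1), this is the inequality in (K4), with a margin of $1/6$. It persists when $\sigma$ is replaced by a sufficiently close smooth map, which is still null-homotopic.

**Step 4: the Morse condition.** Choose $\eta\in(0,\frac14)$ so that $\rho$ is constant on $[0,2\eta]$ and on $[1-\eta,1]$. On $\{h>1-\eta\}$ we have $k=m$, so we take $g_+=m$. On $\{h\le2\eta\}$ we have $k=g_0(y)$, where $g_0=m$ outside a compact subset of $\{|y|<2\}$.

Choose a small function $g_1$, supported in $\{|y|<2\}$, such that $g_-=g_0+g_1$ is Morse. Let $\zeta(c)$ be a cutoff function equal to $1$ for $c\le\eta$ and supported in $[0,2\eta)$. Put
$$K=K_0+\zeta(h)\,g_1 .$$
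Then (K1) holds. On $\{0<h<2\eta\}$ we have $\partial_cK=\frac12+\zeta'g_1$, and elsewhere off the poles $dK=dK_0$. So (K2) holds if $g_1$ is small enough. The perturbation is supported away from both extremal points, so (K3) and (K4) also persist for small $g_1$. ∎

### 5.2. The symplectic form

**Lemma 5.2.** *For all sufficiently large $\mathsf A$, there is $\psi\in\mathrm{Ham}(M,\omega_{S^2}\oplus\mathsf A\,\omega_B)$ such that $\hat h=h\circ\psi^{-1}$ satisfies*
$$\max_{\{\hat h=1\}}G-\min_{\{\hat h=0\}}G<\operatorname{osc}K-1.\tag{5.2}$$

*Proof.* Lift a smooth null-homotopy of $\sigma$ through the bundle $SO(3)\to S^2$. This gives a smooth family $\Theta_s:B\to SO(3)$ with $\Theta_0\equiv\mathrm{id}$ and $\Theta_1(y)N=\sigma(y)$. Then $\Theta_1(y)S=-\sigma(y)$. For each $y$, let $F_s(\cdot,y)$ be the mean-zero Hamiltonian on $S^2$ that generates $s\mapsto\Theta_s(y)$.

Regard $F_s$ as a Hamiltonian on $M$, and let $\psi$ be its time-one map. The $S^2$-component of its vector field does not depend on $\mathsf A$, and the $B$-component is $O(1/\mathsf A)$. As $\mathsf A\to\infty$, the map $\psi$ therefore converges uniformly to $(z,y)\mapsto(\Theta_1(y)z,y)$.

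Since $\{\hat h=1\}=\psi(\{N\}\times B)$ and $\{\hat h=0\}=\psi(\{S\}\times B)$, the left side of (5.2) converges to the left side of (K4). ∎

Fix such $\mathsf A$ and $\psi$ from now on.

### 5.3. The path

Choose smooth functions $a_0,b_0\ge0$ on $[0,1]$, each with integral $1$, supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. For small $\varepsilon>0$, put
$$H_t=a(t)\,h+b(t)\,K,\qquad a=(1-\varepsilon)a_0,\qquad b=\varepsilon b_0+\varepsilon^2 .$$
Let
$$\mathcal P=(\{N\}\times\operatorname{Crit}g_+)\cup(\{S\}\times\operatorname{Crit}g_-).$$
We show that the three assertions of Theorem B hold for all sufficiently small $\varepsilon$.

**Proof of (1).** We have $a\ge0$ and $b>0$. A critical point of $H_t$ with $0<h<1$ would satisfy $dK=-(a/b)\,dh$, contrary to (K2). In the two polar regions of (K1),
$$H_t=(a+b/2)\,h+b\,g_\pm .\tag{5.3}$$
So $H_t$ is Morse with critical set $\mathcal P$. By (K3), its global extremal points are those of $K$.

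**Proof of (2).** Write $\phi_{s,t}=\phi_H^t\circ(\phi_H^s)^{-1}$, and put
$$\alpha=\int_s^ta\ \in[0,1-\varepsilon],\qquad\beta=\int_s^tb\ \in(0,\varepsilon+\varepsilon^2].$$
By (5.3), the polar regions are invariant, and on them
$$\phi_{s,t}=R^{\alpha+\beta/2}\times\phi_{g_\pm}^\beta,\qquad 0<\alpha+\beta/2<1 .$$
The first factor fixes only the pole, nondegenerately. The periods of nonconstant closed orbits of a smooth vector field on a closed manifold have a positive lower bound [Yo]. So for small $\varepsilon$ the second factor fixes only $\operatorname{Crit}g_\pm$. These fixed points are nondegenerate because $g_\pm$ is Morse and $\beta>0$ is small.

It remains to exclude fixed points in the compact set $Z=\{\eta\le h\le1-\eta\}$. The flow of $H_t-\varepsilon^2K$ from time $s$ to time $t$ is $\phi_K^{\beta'}\circ R^\alpha$, where $\beta'=\varepsilon\int_s^tb_0\in[0,\varepsilon]$. Gronwall's inequality gives
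$$\operatorname{dist}_{C^0}\big(\phi_{s,t},\ \phi_K^{\beta'}\circ R^\alpha\big)\le C\varepsilon^2,\tag{5.4}$$
with $C$ independent of $\varepsilon,s,t$.

Suppose there are $\varepsilon_n\to0$, times $s_n<t_n$, and points $x_n\in Z$ fixed by the corresponding maps $\phi_{s_n,t_n}$. Pass to a subsequence with $x_n\to x\in Z$ and $\alpha_n\to\alpha_\infty\in[0,1]$. By (5.4), $R^{\alpha_\infty}x=x$. Hence $\alpha_\infty$ is $0$ or $1$. We compute in a chart around $x$, and note that $dh(x)\ne0$.

*Case $\alpha_\infty=0$.* The trajectory from $x_n$ stays within distance $O(\alpha_n+\beta_n)$ of $x_n$. Integrating Hamilton's equation, and using $a,b\ge0$, gives
$$0=\alpha_nX_h(x)+\beta_nX_K(x)+o(\alpha_n+\beta_n).$$
Divide by $\alpha_n+\beta_n>0$ and pass to a subsequence. We find that a convex combination of $dh(x)$ and $dK(x)$ vanishes. Thus $dK(x)=\kappa\,dh(x)$ with $\kappa\le0$, contrary to (K2).

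*Case $\alpha_\infty=1$.* Put $\mu_n=1-\alpha_n$. Then $\mu_n\to0$, $\mu_n\ge\varepsilon_n\ge\beta'_n$, and $R^{\alpha_n}=R^{-\mu_n}$. By (5.4),
$$0=\beta_n'X_K(x)-\mu_nX_h(x)+o(\mu_n).$$
Divide by $\mu_n$ and pass to a subsequence. We get $dh(x)=\gamma\,dK(x)$ with $\gamma\in[0,1]$, and necessarily $\gamma\neq0$. Thus $dK(x)=\kappa\,dh(x)$ with $\kappa\ge1$, again contrary to (K2).

**Proof of (3).** By (K3), $\operatorname{osc}H_t=a(t)+b(t)\operatorname{osc}K$. Hence
$$\ell(H)=1+\varepsilon(\operatorname{osc}K-1)+O(\varepsilon^2).\tag{5.5}$$

A tilde will denote the class of a path in the universal cover of $\mathrm{Ham}(M)$. Let $\tilde d$ be the bi-invariant Hofer pseudometric there. It satisfies $\tilde d(\tilde\phi^1_F,\tilde\phi^1_{F'})\le\ell(F-F')$. Dropping the term $\varepsilon^2K$ from $H_t$ therefore gives
$$\tilde d\big(\tilde\phi_H^1,\ \tilde\phi_K^\varepsilon\,\tilde R^{-\varepsilon}\,\tilde R^1\big)=O(\varepsilon^2).$$
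The path $t\mapsto\phi_K^{\varepsilon t}R^{-\varepsilon t}$ is generated by $\varepsilon(K-h\circ\phi_K^{-\varepsilon t})=\varepsilon G+O(\varepsilon^2)$. Consequently
$$\tilde d\big(\tilde\phi_H^1,\ \tilde\phi_G^\varepsilon\,\tilde R^1\big)=O(\varepsilon^2).\tag{5.6}$$

Since $\psi$ is Hamiltonian, the loop $R^t$ is homotopic, as a loop based at the identity, to $\psi R^t\psi^{-1}$. The latter is generated by $\hat h$. So $\tilde\phi_G^\varepsilon\tilde R^1$ is represented by the path $t\mapsto\phi_G^{\varepsilon t}\circ\psi R^t\psi^{-1}$, whose Hamiltonian is
$$\varepsilon G+\hat h\circ\phi_G^{-\varepsilon t}=(\hat h+\varepsilon G)\circ\phi_G^{-\varepsilon t}.$$
This path has length $\operatorname{osc}(\hat h+\varepsilon G)$. As $\varepsilon\to0$, the maximum points of $\hat h+\varepsilon G$ accumulate on $\{\hat h=1\}$, and its minimum points accumulate on $\{\hat h=0\}$. Together with (5.6), this gives
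$$\tilde d(\mathrm{id},\tilde\phi_H^1)\le1+\varepsilon\Big(\max_{\{\hat h=1\}}G-\min_{\{\hat h=0\}}G\Big)+o(\varepsilon).$$
By (5.2) and (5.5), the right side is strictly less than $\ell(H)$ for small $\varepsilon$. So the homotopy class of $\{\phi_H^t\}$ contains a shorter path. ∎
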